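# Entropy and orbit equivalence for amenable group actions

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\Gamma$ be an infinite finitely generated group whose balls grow like $r^d$, and let $T$ and $S$ be free ergodic measure-preserving actions of $\Gamma$. Such actions are always orbit equivalent. We ask how much information the cocycles of the orbit equivalence must carry. Each of the two cocycles, evaluated at a group element, partitions the space according to its values. Call the orbit equivalence *$p$-Shannon* if the information functions of all these partitions lie in $L^p$. For $p=1$ this is the Shannon orbit equivalence of Kerr and Li.

THEOREM 0.1. *The actions $T$ and $S$ admit a $(1/d)$-Shannon orbit equivalence if and only if $h(T)=h(S)$. Whatever their entropies, they admit an orbit equivalence that is $p$-Shannon for every $p<1/d$.*

In particular, two ergodic transformations are Shannon orbit equivalent exactly when they have the same entropy. The proof uses the orbit invariance of conditional entropy in one direction and the weak Pinsker property in the other.

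## 1. Introduction

Orbit equivalence forgets entropy, since all free ergodic actions of countably infinite amenable groups are orbit equivalent [9], [14]. Rudolph and Weiss [17] found what remains. Entropy conditioned on a factor that determines the cocycles is preserved, and from this they deduced that completely positive entropy forces mixing of all orders. An orbit equivalence can therefore change entropy only through information recorded in its cocycles. This suggests looking for a bound on that information which is strong enough to preserve entropy and weak enough to preserve nothing else. We find such a bound for every group of polynomial growth. Under the resulting relation, entropy classifies all free ergodic actions, as it classifies the Bernoulli actions under isomorphism.

Sufficient conditions for preserving entropy have been studied before. For $\mathbb Z$, integrable cocycles force conjugacy up to time reversal [3]. Austin [1] used the theorem of [17] to show that integrable orbit equivalence preserves entropy for finitely generated amenable groups. Kerr and Li [12], [13] weakened integrability to finiteness of the Shannon entropy of the cocycles. We weaken it further, to the exponent $1/d$, for every amenable group of growth at least $r^d$ with $d>1$.

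Less was known in the converse direction. Carderi, Joseph, Le Maître and Tessera [5] showed that Shannon orbit equivalence is weaker than conjugacy up to time reversal. Kerr and Li [13] showed that every odometer is Shannon orbit equivalent to the universal one. Correia added many rank-one systems [7] and examples that are not loosely Bernoulli [8]. To our knowledge it was open, even for $\mathbb Z$, whether entropy is the only invariant and whether the relation is transitive. Rudolph's theory of restricted orbit equivalence [16], [11] contains an equivalence classified by entropy, and we borrow from it the plan of reaching one action as a limit of conjugates of the other. That equivalence controls the entropy *rate* of a rearrangement, which does not bound the information in a single value of its cocycle.

Here is the reason for the exponent. We cut orbits into cells of radius $r$ and move each cell rigidly to a place where its name is wanted. In an action of entropy $\delta$, it takes about $\delta r^d$ units of information to describe such a move. Only the boundaries of the cells, a fraction of about $1/r$ of the points, see this information in the cocycle. The cost in $L^p$ is therefore about $\delta^p r^{dp-1}$. For $p<1/d$ this is negligible. For $p=1/d$ it is $\delta^{1/d}$, and Austin's weak Pinsker theorem [2] lets us take $\delta$ as small as we like when the entropies agree.

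Section 2 states the results and derives the main theorem from two others, Theorems 2.5 and 2.7. Section 3 constructs the cells and proves Theorem 2.7, which moves them. Section 4 proves Theorem 2.5, the invariance of entropy. Section 5 shows that for $\mathbb Z^d$, $d\ge2$, the exponent $1/d$ cannot be replaced by $1$, and lists some questions.

## 2. Statements of results and proof of main theorem

Actions preserve a standard probability measure, always written $\mu$, and null sets are ignored. Partitions are regarded as functions, and $H$ denotes Shannon entropy.

Fix a finite symmetric generating set $\Sigma$ of $\Gamma$. Write $|g|$ for word length and $\Gamma_r$ for the ball of radius $r$. On an orbit of a free action, the distance from $x$ to $T_gx$ is $|g|$. The *$\Gamma_r$-name* of a function $f$ at $x$ is $(f(T_gx))_{g\in\Gamma_r}$. We say $\Gamma$ has *polynomial growth of degree $d\geq1$* if $|\Gamma_r|/r^d$ is bounded above and away from zero. These are exactly the infinite finitely generated virtually nilpotent groups [10].

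*Definition* 2.1. The information function of a countably valued function $f$ is
$$I_f(x)=-\log\mu\{f=f(x)\}.$$
Suppose free actions $T$ of $\Gamma$ and $S$ of $\Gamma'$ have the same orbits. Their cocycles are defined by
$$T_gx=S_{\alpha(g,x)}x,\qquad S_{g'}x=T_{\beta(g',x)}x .$$
For $0<p\le 1$, the cocycle $\alpha$ is *$p$-Shannon* if $I_{\alpha(g,\cdot)}\in L^p$ for every $g$. Two actions are *$p$-Shannon orbit equivalent* if they have isomorphic copies with the same orbits and with both cocycles $p$-Shannon.

A *code* on a countable set is a function $w$ with values in $[0,\infty]$ such that $\sum e^{-w}\le1$.

LEMMA 2.2. *We have $I_f\in L^p$ if and only if $w(f)\in L^p$ for some code $w$. If $f$ is a function of $(f_1,\dots,f_m)$ and $w_1,\dots,w_m$ are codes, then some code $w$ satisfies $w(f)\le\sum w_i(f_i)$.*

*Proof.* The function $I_f$ is itself of the form $w(f)$. For any code, $\mu\{I_f>w(f)+t\}\le e^{-t}$. For the second claim, let $w(a)$ be the infimum of $\sum w_i(a_i)$ over the tuples that produce $a$. □

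By the cocycle identity, it is therefore enough to check Definition 2.1 on generators. Our main result is the following.

THEOREM 2.3. *Let $\Gamma$ have polynomial growth of degree $d$, and let $T$ and $S$ be free ergodic actions of $\Gamma$.*

(I) *They are $(1/d)$-Shannon orbit equivalent if and only if $h(T)=h(S)$. The value $\infty$ is allowed.*

(II) *They always admit an orbit equivalence that is $p$-Shannon for every $p<1/d$.*

COROLLARY 2.4. *Two aperiodic ergodic transformations are Shannon orbit equivalent if and only if they have the same entropy. In particular this relation is transitive, and every such transformation is Shannon orbit equivalent to the dyadic odometer or to a Bernoulli shift.*

The invariance of entropy holds for many more groups and needs only one of the two cocycles.

THEOREM 2.5. *Let $\Gamma$ be finitely generated and amenable, with $|\Gamma_r|\ge c r^d$ for some $c>0$ and some real $d>1$. Let $T$ be a free ergodic action of $\Gamma$, and let $S$ be a free action of a countable amenable group with the same orbits. If $\alpha$ is $(1/d)$-Shannon, then $h(T)\le h(S)$.*

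For example, a large multiple of $1+|g|$ is a code on any finitely generated group. So between amenable groups growing faster than every power of $r$, entropy is preserved as soon as the word lengths of the cocycles lie in $L^p$ for some $p>0$.

*Definition* 2.6. Let $T$ and $S$ be actions of $\Gamma$ on $Y$ and $Z$. The *defect* of a measure isomorphism $\theta:Y\to Z$ is
$$\operatorname{def}\theta=\max_{s\in\Sigma}\mu\{\theta T_s\ne S_s\theta\}.$$
Note that $\mu\{\theta T_g\neq S_g\theta\}\le|g|\operatorname{def}\theta$.

We use the following known facts about free ergodic actions of countably infinite amenable groups.

(A) If $T$ and $S$ have the same orbits, and their cocycles are measurable with respect to a $T$-invariant $\sigma$-algebra $\mathcal A$, then $h(T|\mathcal A)=h(S|\mathcal A)$ [17, Theorem 2.6].

(B) For invariant $\mathcal A$ we have $h(T)=h(T,\mathcal A)+h(T|\mathcal A)$, where $h(T,\mathcal A)$ is the entropy of the factor [19].

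(C) Bernoulli actions of equal entropy are isomorphic [15]. If $0<t<h(T)$, then $T$ is the product of a Bernoulli action and a free ergodic action of entropy $t$. Indeed, [2] gives a product with a factor of entropy less than $t$, and we enlarge that factor by a piece of the Bernoulli part.

(D) If $h(T)<\delta\le\log2$, then $T$ has a two-set generator $R$ with $H(R)<\delta$ [18, Corollary 1.3].

(E) If $\Gamma$ has polynomial growth, any two of its free actions admit measure isomorphisms of arbitrarily small defect. Indeed, $\Gamma$ is residually finite and so has a Følner sequence of tiles [20]. Each tile is the shape of a Rokhlin tower of nearly full measure in every free action [15], and we map one such tower onto another.

(F) The orbit relation is an increasing union of finite equivalence relations [14], [6].

The next theorem is the main step of the construction. It says that a rough conjugacy $\theta$ can be exchanged for a much better one $\theta_k$, at the price of a cheap rearrangement $V$. The order of the quantifiers is important.

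THEOREM 2.7. *Let $\Gamma$ have polynomial growth of degree $d$. There is a constant $C$ with the following property.*

*Let $T$ on $Y$ and $S$ on $Z$ be free ergodic actions, let $\delta>0$, and let $0<\varepsilon<1$. Let $R,R'$ be finite partitions of $Y,Z$ with $H(R)+H(R')\le\delta$. Let $Q,Q'$ be finite partitions measurable with respect to the factors generated by $R,R'$ respectively.*

*For every sufficiently large $r$ there is an $\eta>0$, and for every $\theta:Y\to Z$ with $\operatorname{def}\theta<\eta$ there is an integer $D$, such that the following holds. If $\operatorname{def}\theta_k\to0$, then for all large $k$ there is a measure-preserving bijection $V=V_k$ of $Y$, of the form $Vy=T_{c(y)}y$, with these properties:*

1) $|c|\le D$.

2) $\mu\{VT_s\ne T_sV\}\le C/r$ *for $s\in\Sigma$.*

3) *Some code $w$ satisfies $\int\big(w(c)-C\delta r^d/\varepsilon\big)^+d\mu\le 1/r$.*

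4) *The map $\theta^{-1}\theta_kV$ preserves the function $(Q,Q'\circ\theta)$ off a set of measure $8\varepsilon$.*

5) *There are finite partitions $Q_1,Q_1'$, independent of $k$, such that $c(y)$ agrees with some function of $(Q_1(y),Q_1'(\theta_ky))$ off a set whose measure tends to $0$.*

We now prepare the proof of Theorem 2.3. Let $T$ act on $X$ and $S$ on $X'$.

First we explain how a rearrangement of $Y$ carries a Bernoulli coordinate along at no extra cost. Let $B=K^\Gamma$ be a Bernoulli action, with $(\sigma_gb)_{g'}=b_{g'g}$. We allow $K$ to be a single point. Given $Vy=T_{c(y)}y$, define $a(g,y)$ by $V^{-1}T_gVy=T_{a(g,y)}y$. Then
$$a(g,y)=g'\quad\Longleftrightarrow\quad g=c(T_{g'}y)\,g'\,c(y)^{-1}. \tag{2.1}$$
In particular, $a(g,y)=g$ exactly when $V$ commutes with $T_g$ at $y$.

The map $g\mapsto a(g,y)$ is a bijection of $\Gamma$. Hence
$$\Phi_V(b,y)=(b^y,Vy),\qquad b^y_g=b_{a(g,y)},$$
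is a measure isomorphism of $B\times Y$. The cocycle identity for $a$ gives
$$\Phi_V^{-1}(\sigma\times T)_g\Phi_V(b,y)=(\sigma\times T)_{a(g,y)}(b,y). \tag{2.2}$$

*Definition* 2.8. Let $Y,Z$ be free ergodic actions, and suppose $X'$ is identified, as an action, with $B\times Z$.

A *chart* is a measure isomorphism $\Phi:X\to B\times Y$. It defines an action $T^\Phi=\Phi^{-1}(\sigma\times T)\Phi$ on $X$. The chart has *range $D$* if $T^\Phi$ has the same orbits as $T$, and $T^\Phi_gx=T_{g'}x$ implies $g'\in\Gamma_Dg\Gamma_D$.

A *tame sequence of range $D$ over $(B,Y,Z)$* consists of charts $\Phi_k$ of range $D$ and isomorphisms $\theta_k:Y\to Z$ with $\operatorname{def}\theta_k\to0$, subject to one condition. For every finite partition $P$ of $X$ and every $\varepsilon>0$ there are $L$ and finite partitions $Q,Q'$ such that, for all large $k$, the function $P\circ\Phi_k^{-1}$ agrees off a set of measure $\varepsilon$ with some function of
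$$\big(b|_{\Gamma_L},\,Q(y),\,Q'(\theta_ky)\big).$$

The point of tameness is that $L$, $Q$ and $Q'$ are fixed before the defect is.

LEMMA 2.9. *Let $\Phi$ be a chart of range $D_0$. Suppose that $Y=B'\times Y'$ and $Z=B'\times Z'$ with $B'$ Bernoulli, and that $\theta_k=\mathrm{id}\times\theta_k'$ with $\operatorname{def}\theta'_k\to0$. If the $V_k$ satisfy* 1) *and* 5) *of Theorem* 2.7, *then $(\Phi_{V_k}\Phi,\theta'_k)$ is a tame sequence of range $D_0+D$ over $(B\times B',Y',Z')$.*

*Proof.* The range follows from (2.1) and (2.2).

Given $P$, approximate $P\circ\Phi^{-1}$ by a function of $(b|_{\Gamma_L},Q_0(y))$, where $Q_0$ is a finite partition. Put $(\tilde b,\tilde y)=\Phi_{V_k}(b,y)$. Then $y=T_g\tilde y$ for the unique $g\in\Gamma_D$ with $c(T_g\tilde y)g=\mathrm{id}$. By (2.1), the pair $(b|_{\Gamma_L},Q_0(y))$ is therefore a function of $\tilde b|_{\Gamma_{L+2D}}$ and of the $\Gamma_{L+D}$-name of $(c,Q_0)$ at $\tilde y$.

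By 5), and because the defects tend to zero, that name agrees off a set of measure $o(1)$ with a function of $(Q_2(\tilde y),Q_2'(\theta_k\tilde y))$. Here $Q_2$ is the $\Gamma_{L+D}$-name of $(Q_0,Q_1)$ and $Q_2'$ is the $\Gamma_{L+D}$-name of $Q'_1$. Neither depends on $k$.

Finally, approximate $Q_2$ by a function of finitely many coordinates of $B'$ and a finite partition of $Y'$. Approximate $Q_2'$ in the same way on $B'\times Z'$. Since $\theta_k$ preserves measure and fixes the $B'$ coordinate, these errors do not depend on $k$. □

LEMMA 2.10. *For each $D_0$ there is an $A=A(D_0)\ge1$ with the following property. Let $\Phi$ be a chart of range $D_0$, and let $V$ satisfy* 2) *and* 3) *of Theorem* 2.7. *Let $\alpha,\beta$ be the cocycles between $T$ and $T^\Phi$, and let $\alpha',\beta'$ be those between $T$ and $T^{\Phi_V\Phi}$.*

*Then there are a set $G$ with $\mu(G)\le A/r$ and a code $w'$ such that, for each $s\in\Sigma$, we have $\alpha'(s,\cdot)=\alpha(s,\cdot)$ and $\beta'(s,\cdot)=\beta(s,\cdot)$ off $G$, and*
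$$\int_G \big(w'(\alpha'(s,x))^p+w'(\beta'(s,x))^p\big)\,d\mu\le A\big((\delta/\varepsilon)^pr^{dp-1}+1/r\big)\qquad(0<p\le1).$$

*Proof.* Regard $c$ as a function on $X$ by means of $\Phi$. Put $x'=T_s^{\Phi_V\Phi}x$. By (2.1) and (2.2),
$$\alpha'(s,x)=c(T_sx)\,\alpha(s,x)\,c(x)^{-1},\qquad \beta'(s,x)\in\Gamma_{D_0}\,c(x')^{-1}s\,c(x)\,\Gamma_{D_0},$$
and $\alpha(s,x)\in\Gamma_{2D_0+1}$.

Let $G$ be the set of points whose $Y$ coordinate is one where $V$ fails to commute with some $T_g$, $g\in\Gamma_{2D_0+1}$. Off $G$ the cocycles are unchanged. By 2), $\mu(G)$ is at most a constant depending on $D_0$, divided by $r$.

Each new value is determined by two values of $c$ and by one of boundedly many other possibilities. Lemma 2.2 thus gives a code for which its length is at most $w(c(x))+w(c(x_1))+A_0$. Here $A_0$ depends only on $D_0$, and $x_1$ is $T_sx$ or $x'$. In either case $x\mapsto x_1$ preserves measure.

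By 3), $w(c)\le C\delta r^d/\varepsilon+u$ with $u\ge0$ and $\int u\le1/r$. Integrate over $G$, using the subadditivity of $t\mapsto t^p$ and the inequality $u^p\le1+u$. □

*Proof of Theorem* 2.3. The necessity of equal entropy in (I) follows from Theorem 2.5, applied in both directions, when $d\ge2$. When $d=1$ the group is virtually cyclic, and it is the theorem of Kerr and Li [13] that Shannon orbit equivalence preserves entropy for free actions of finitely generated virtually abelian groups.

We construct the orbit equivalences for (I) and (II) together. In case (I) assume $h(T)=h(S)$ and put $p_n=1/d$. In case (II) put $p_n=n/((n+1)d)$. Let $P_n$ and $P'_n$ be refining sequences of finite partitions that generate the $\sigma$-algebras of $X$ and $X'$.

*The induction.* Stage $n$ starts with a tame sequence of some range $D_n$ over some $(B,Y,Z)$. Put
$$\varepsilon=2^{-n},\qquad A=A(D_n),\qquad \delta_n=\varepsilon(\varepsilon/A)^d.$$
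In case (I) we also require $h(Y)=h(Z)<\delta_n/2$.

In case (II), and when the common entropy is zero, we take $B$ trivial, $Y=X$ and $Z=X'$ at every stage. Otherwise we start by using (C) to write $X\cong B\times Y$ and $X'\cong B\times Z$, with $0<h(Y)=h(Z)<\delta_1/2$. At stage $1$ all charts are equal to the isomorphism of actions $X\to B\times Y$, so $D_1=0$, and the $\theta_k$ come from (E). This sequence is tame.

To carry out stage $n$, associate to each term $(\Phi,\theta)$ of the sequence the isomorphism
$$\Theta=(\mathrm{id}\times\theta)\Phi:X\to X'.$$
Use tameness for $P_n$, and approximate $P'_n$ directly on $B\times Z$. This gives $L,Q,Q'$ such that, for all late terms, $(P_n,P_n'\circ\Theta)\circ\Phi^{-1}$ agrees off a set of measure $2\varepsilon$ with a function of
$$\big(b|_{\Gamma_L},\,Q(y),\,Q'(\theta y)\big). \tag{2.3}$$

In case (I), let $\delta=\delta_n$, and use (D) to choose generators $R,R'$ with $H(R)+H(R')\le\delta$. In case (II), let $R=Q$, $R'=Q'$ and $\delta=H(Q)+H(Q')+1$. In either case we can fix $r$, large enough for Theorem 2.7, such that
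$$A/r\le\varepsilon,\qquad A(\delta/\varepsilon)^{p_n}r^{dp_n-1}\le\varepsilon,\qquad CL|\Gamma_L|/r\le\varepsilon. \tag{2.4}$$

Theorem 2.7 now gives $\eta$. Fix a late term $(\Phi,\theta)$ with $\operatorname{def}\theta<\min(\eta,\varepsilon)$. Write $T^{(n)}=T^\Phi$ and $\Theta_n=\Theta$ for this term. Theorem 2.7 then gives $D$. Put $D_{n+1}=D_n+D$, which determines $\delta_{n+1}$.

In case (I) with positive entropy, use (C) to write $Y=B'\times Y'$ and $Z=B'\times Z'$ with $0<h(Y')=h(Z')<\delta_{n+1}/2$. Otherwise take $B'$ trivial. Choose $\theta_k':Y'\to Z'$ by (E), and apply Theorem 2.7 to $\theta_k=\mathrm{id}\times\theta'_k$. Lemma 2.9 supplies the tame sequence that starts stage $n+1$.

*Convergence of the isomorphisms.* Whichever term $k$ is selected at stage $n+1$, we have
$$\Phi\,\Theta_n^{-1}\Theta_{n+1}\,\Phi^{-1}(b,y)=\big(b^y,\ \theta^{-1}\theta_kV_ky\big).$$
By 2) and (2.4), $b^y$ agrees with $b$ on $\Gamma_L$ off a set of measure $\varepsilon$. Together with 4), this shows that the displayed map preserves (2.3) off a set of measure $9\varepsilon$. Hence $\Theta_n^{-1}\Theta_{n+1}$ preserves both $P_n$ and $P'_n\circ\Theta_n$ off a set of measure $13\cdot2^{-n}$.

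It follows that $\Theta_nE$ and $\Theta_n^{-1}E'$ are Cauchy in measure for all measurable $E\subseteq X$ and $E'\subseteq X'$. So $\Theta_n$ converges weakly to a measure isomorphism $\Theta_\infty$.

*Convergence of the cocycles.* Let $\alpha_n,\beta_n$ be the cocycles between $T$ and $T^{(n)}$. Lemma 2.10 and (2.4) give sets $G_n$ with $\mu(G_n)\le2^{-n}$, off which the cocycles do not change on generators. They also give codes $w_n$ with
$$\int_{G_n}\big(w_n(\alpha_{n+1}(s,x))^{p_n}+w_n(\beta_{n+1}(s,x))^{p_n}\big)\,d\mu\le2^{1-n}. \tag{2.5}$$

By Borel–Cantelli, for almost every $x$ the sequences $\alpha_n(s,x)$, $\beta_n(s,x)$ and $T^{(n)}_gx$ are eventually constant. The limits $\alpha,\beta,T^{(\infty)}$ satisfy
$$T_sx=T^{(\infty)}_{\alpha(s,x)}x,\qquad T^{(\infty)}_sx=T_{\beta(s,x)}x.$$
Thus $T^{(\infty)}$ is an action with the same orbits as $T$. Since $\mu\{\Theta_nT^{(n)}_s\ne S_s\Theta_n\}\le2^{-n}$, the limit $\Theta_\infty$ is an isomorphism of $T^{(\infty)}$ with $S$.

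It remains to bound the information. Let $w_0$ equal $\log|\Sigma|$ on $\Sigma$ and $\infty$ elsewhere. Then $w=\inf_{n\ge0}(w_n+n+1)$ is a code. The value $\alpha(s,x)$ is $\alpha_{n+1}(s,x)$ for the last $n$ with $x\in G_n$, and it is $s$ if there is no such $n$. Hence
$$\int w(\alpha(s,x))^p\,d\mu\le(\log|\Sigma|+1)^p+\sum_{n\ge1}\int_{G_n}\big(w_n(\alpha_{n+1}(s,x))^p+n+1\big)\,d\mu .$$
Every term is finite by Lemma 2.10. When $p\le p_n$ we have $w_n^p\le1+w_n^{p_n}$. So (2.5) shows that the series converges for $p=1/d$ in case (I), and for every $p<1/d$ in case (II). The same estimate holds for $\beta$, and Lemma 2.2 completes the proof. □

## 3. Castles in groups of polynomial growth and proof of Theorem 2.7

In this section $\Gamma$ has polynomial growth of degree $d$. The constants $C,C_0,C_1$ depend only on $\Gamma$ and $\Sigma$.

A *castle* will mean a measurable partition of all the orbits of a free action into finite *cells*, each with a marked point called its *center*. The *shape* of the cell $E$ with center $n$ is $\{g:T_gn\in E\}$. We use without comment that a measurable graph of bounded degree has measurable maximal independent sets, and has a measurable coloring with one color more than its maximal degree.

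We first need cells with the least possible boundary. The construction is the ball carving familiar from metric geometry, as in [4].

LEMMA 3.1. *For every free action and every integer $r\ge8$ there is a castle with these properties:*

1) *All shapes lie in $\Gamma_r$, and there are at most $r^C$ of them.*

2) *The set of centers has measure at most $Cr^{-d}$.*

3) *For every $g$, the set of $y$ for which $y$ and $T_gy$ lie in different cells has measure at most $C|g|/r$.*

*Proof.* Put $m=\lfloor r/4\rfloor$. Let $N$ be a maximal measurable set whose points are at mutual distance greater than $m$. Comparing volumes shows that $\mu(N)\le Cr^{-d}$, and that a ball of radius $4m$ contains at most $C_0$ points of $N$. Color $N$ with $C_0$ ordered colors, so that points within distance $4m$ receive different colors.

For an integer $t$ with $m\le t<2m$, assign each $y$ to the point of least color among the points of $N$ within distance $t$ of $y$. The fibers of this assignment are the cells, and they have diameter at most $r$. Mark a point in each cell by a fixed rule. The shape is determined by the positions and colors of the points of $N$ within distance $4m$ of the point owning the cell. This proves 1) and 2).

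If $y$ has a neighbor in another cell, some point of $N$ is at distance $t$ or $t+1$ from $y$. For each $y$ this happens for at most $2C_0$ values of $t$. So for some $t$ it happens only on a set of measure at most $2C_0/m$. This proves 3) for generators, and the general case follows along a geodesic. □

The next lemma is a form of the ergodic theorem on castles [17, Theorem 3.8]. We need it to be uniform in $\theta$.

LEMMA 3.2. *Let $Y,Z$ be free and ergodic. Let $f:Y\to[0,1]$ and $f':Z\to[0,1]$ have the same integral, and let $\zeta>0$. Suppose $\rho$ is large enough and $\operatorname{def}\theta$ is small enough. Then a castle in $Y$ given by Lemma* 3.1 *with parameter $\rho$, with set of centers $N$, satisfies*
$$\int_N\Big|\sum_{y\in\operatorname{cell}(n)}\big(f(y)-f'(\theta y)\big)\Big|\,d\mu(n)<\zeta .$$

*Proof.* Put $u=f-f'\circ\theta$. By the mean ergodic theorem, there is a finite $F\subset\Gamma$ over which the averages of $f$ and of $f'$ are within $\zeta/4$ of their integrals in $L^1$. If the defect is small, the average of $u\circ T_g$ over $g\in F$ then has $L^1$ norm less than $3\zeta/4$.

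The sums of $u$ and of $u\circ T_g$ over a cell $E$ differ by at most $2\#\{y\in E:T_gy\notin E\}$. The integral of this bound over $N$ is at most $2C|g|/\rho$. For large $\rho$ this is less than $\zeta/4$ for all $g\in F$. □

*Proof of Theorem* 2.7. Choose $L$ so that $Q$ and $Q'$ each agree, off a set of measure $\varepsilon$, with a function of the $\Gamma_L$-name of $R$ and $R'$ respectively. Let $r$ be large, and take a castle in $Y$ from Lemma 3.1 with parameter $r$. The word *cell* will refer to this castle.

*Types.* Put $\mathbf R=(R,R'\circ\theta)$, so that $H(\mathbf R)\le\delta$. Call the cell with center $n$ *sound* if $\theta T_gn=S_g\theta n$ for all $g\in\Gamma_r$. Choose $\eta$ so small that $\operatorname{def}\theta<\eta$ implies the following:

- The unsound cells cover less than $1/(4r)$ of $Y$.
- The function $(Q,Q'\circ\theta)$ agrees, off a set of measure $3\varepsilon$, with a function of the $\Gamma_L$-name of $\mathbf R$.

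Call a cell *plain* if the sum of $I_{\mathbf R}$ over it is at most $\delta|\Gamma_r|/\varepsilon$. By Markov's inequality, the centers of the other cells have measure at most $\varepsilon/|\Gamma_r|$. So those cells cover at most $\varepsilon$.

The *type* of a sound cell is its shape, together with the values of $\mathbf R$ on it if the cell is plain. A given shape carries at most $\exp(\delta|\Gamma_r|/\varepsilon)$ plain names. The number of types is therefore less than
$$M=r^C\big(e^{\delta|\Gamma_r|/\varepsilon}+2\big).$$

Let $\tau(y)$ be the type of the cell if $y$ is the center of a sound cell, and a blank otherwise. Put $\tau'=\tau\circ\theta^{-1}$.

If $\tau'(\theta_kn)$ is a type with shape $F$, call $\{T_gn:g\in F\}$ a *target* of that type, with center $n$. Suppose also that $\theta_kT_gn=S_g\theta_kn$ for all $g\in\Gamma_r$. Then
$$\theta^{-1}\theta_k\text{ maps the target onto a cell of the same type, respecting positions.} \tag{3.1}$$
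In particular, such targets are pairwise disjoint.

*Columns.* Take a second castle in $Y$ from Lemma 3.1, with parameter $\rho\ge r$, and call its members *columns*. A column is *good* if $\theta_kT_gy=S_g\theta_ky$ for all its points $y$ and all $g\in\Gamma_{2\rho}$.

In each good column, and for each type, select by a fixed rule equally many cells and targets of that type contained in the column, as many as possible.

We claim that $\rho$ can be chosen, independently of the sequence $\theta_k$, so that for all large $k$ the selected cells cover all but $1/r$ of $Y$. A sound cell can be lost for three reasons.

- Its center may lie in a column that is not good. For fixed $\rho$, these columns have measure tending to $0$ with $k$.
- A cell or target may cross the boundary of its column. The centers concerned have measure at most $Cr|\Gamma_r|/\rho$, by Lemma 3.1.
- A column may contain different numbers of cell centers and target centers of some type. Lemma 3.2, applied to the indicators of the level sets of $\tau$ and $\tau'$, makes the total discrepancy as small as we wish.

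Each lost center accounts for at most $|\Gamma_r|$ points, so the claim follows. Fix such a $\rho$ and put $D=2\rho$.

*Matching.* We now have two partitions of each good column into *pieces*. The source pieces are the selected cells and the remaining single points. The target pieces are the selected targets and the remaining single points. Give all the single points one additional type. The two partitions then have equally many pieces of each type, and there are at most $M$ types.

We match the pieces greedily, trying one group element at a time. Greedy matchings of small entropy also appear in [5]. Let $t_1=\mathrm{id}$, and let $t_2,t_3,\dots$ be independent and uniform in $\Gamma_D$. The same sequence is used in every column. In round $j$, match an unmatched source piece with center $n$ to the target piece with center $T_{t_j}n$, provided there is such a piece in the same column, it is unmatched, and it has the same type.

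Suppose a column has $u_a$ unmatched source pieces of type $a$ before a random round, and put $u=\sum u_a$. It has the same numbers of unmatched target pieces. Each of the possible pairs is matched with probability $1/|\Gamma_D|$. So the expected number of new matches is
$$\sum_a u_a^2/|\Gamma_D|\ \ge\ u^2/(M|\Gamma_D|).$$
Let $U_j$ be the expected number of unmatched source pieces in the column after $j$ rounds. Jensen's inequality gives $U_{j+1}\le U_j-U_j^2/(M|\Gamma_D|)$, and hence
$$U_{j+1}\le M|\Gamma_D|/j.$$

Let $\kappa(y)$ be the round in which the source piece containing $y$ is matched, with $\kappa=1$ outside the good columns. The centers of the columns have measure at most $C\rho^{-d}$, and each piece has at most $|\Gamma_r|$ points. Therefore
$$\mathbb E\,\mu\{\kappa>t\}\le C_1M|\Gamma_r|/t\qquad(t\ge2),$$
where we may assume $C_1\ge1$. This bound does not involve $\rho$.

Put $J=2C_1rM|\Gamma_r|$. Integrating against $dt/t$ over $[J,\infty)$, we find a sequence $(t_j)$ for which
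$$\int\log^+(\kappa/J)\,d\mu\le\frac1{2r}. \tag{3.2}$$
Fix this sequence. Almost every piece is then matched.

Let $V$ carry each source piece to its partner, respecting positions, and let $V$ be the identity outside the good columns. It permutes each column, so it is a measure-preserving bijection.

*Verification.* Property 1) holds because columns have diameter at most $D$.

The map $V$ commutes with $T_s$ at $y$ whenever $y$ and $T_sy$ lie in the same selected cell. Lemma 3.1 and the claim above therefore give 2).

If $y$ has position $g\in\Gamma_r$ in its piece, then $c(y)=g\,t_{\kappa(y)}\,g^{-1}$. Since $j\mapsto\log(2j^2)$ is a code on the positive integers, Lemma 2.2 gives a code $w$ with
$$w(c)\le\log|\Gamma_r|+\log(2\kappa^2)\le\log\big(2|\Gamma_r|J^2\big)+2\log^+(\kappa/J).$$
The first term on the right is $2\delta|\Gamma_r|/\varepsilon+O(\log r)$, which is at most $C\delta r^d/\varepsilon$ for large $r$. Now (3.2) gives 3).

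For 4), suppose the ball of radius $L$ about $y$ lies in a selected plain cell. By (3.1), the function $\mathbf R$ has the same $\Gamma_L$-name at $y$ and at $\theta^{-1}\theta_kVy$. For large $r$, this applies to all $y$ outside a set of measure $2\varepsilon$. Since $\theta^{-1}\theta_kV$ preserves measure, it preserves $(Q,Q'\circ\theta)$ off a set of measure $2\varepsilon+6\varepsilon$.

Finally, on a good column $V$ is determined by the shape of the column and by the values of $\tau$ and $\tau'\circ\theta_k$ on it. Let $Q_1(y)$ record the shape of the column of $y$, the position of $y$ in it, and the $\Gamma_D$-name of $\tau$ at $y$. Let $Q_1'$ be the $\Gamma_D$-name of $\tau'$. On good columns, $c(y)$ is a function of $(Q_1(y),Q_1'(\theta_ky))$. This proves 5). □

## 4. Conditional entropy and proof of Theorem 2.5

We follow the strategy of Austin [1] and of Kerr and Li [12]. We restrict the cocycle to a sparse set and show that the restriction is described by a factor of small entropy. The new difficulty is that the cocycle may have infinite Shannon entropy on every generator. We therefore connect the sparse set at all scales at once, avoiding at each scale the edges that are too expensive for it.

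The first lemma is a version of (A) for a cocycle known only on a subset. It is essentially due to Austin [1], and we include a proof.

LEMMA 4.1. *Let $T$ and $S$ be free ergodic actions of countably infinite amenable groups with the same orbits. Let $\mathcal A$ be a $T$-invariant $\sigma$-algebra on which $T$ is free, and let $E\in\mathcal A$ have positive measure. Suppose that for every $g$, the restriction of $\alpha(g,\cdot)$ to $E\cap T_g^{-1}E$ is $\mathcal A$-measurable. Then*
$$h(T)\le h(S)+h(T,\mathcal A).$$

*Proof.* Shrinking $E$, we may assume that $\mu(E)=1/m$ for an integer $m$. Let $\mathcal A'$ be the $S$-invariant $\sigma$-algebra generated by the subsets of $E$ that belong to $\mathcal A$. For such a subset $E_1$,
$$E\cap S_{g'}^{-1}E_1=\bigcup_g\{x\in E\cap T_g^{-1}E_1:\alpha(g,x)=g'\}\in\mathcal A.$$
So $\mathcal A$ and $\mathcal A'$ have the same trace on $E$.

By ergodicity, there are injections $\phi_1,\dots,\phi_m$ of $E$, of the form $\phi_i(x)=T_{g_i(x)}x$ with $g_i$ measurable for $\mathcal A$, whose images partition $X$. Likewise there are injections $\psi_i(x)=S_{g'_i(x)}x$ of $E$, with $g'_i$ measurable for $\mathcal A'$, whose images partition $X$. Define $V$ by $V\phi_i=\psi_i$. This map preserves orbits and carries $\mathcal A$ onto $\mathcal A'$. Put $T'=VTV^{-1}$.

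Given $x$ and $g$, write $x=\phi_i(x_0)$ and $T_gx=\phi_j(x_1)$, with $x_1=T_{\bar g}x_0$. Then
$$T'_g(Vx)=S_{\gamma}(Vx),\qquad \gamma=g'_j(x_1)\,\alpha(\bar g,x_0)\,g_i'(x_0)^{-1}.$$
The element $\gamma$ is an $\mathcal A$-measurable function of $x$, and hence an $\mathcal A'$-measurable function of $Vx$. By (A),
$$h(T|\mathcal A)=h(T'|\mathcal A')=h(S|\mathcal A')\le h(S).$$
Now apply (B). □

The second lemma says that once infinite clusters have been formed, joining them costs arbitrarily little. A *label* is a countably valued function. A label *records* an edge $(x,T_gx)$ if its value at $x$ specifies both $g$ and $\alpha(g,x)$.

LEMMA 4.2. *Let $\mathcal E$ be a measurable subrelation of the orbit relation on a set $E$, with all classes infinite, and let $\varepsilon>0$. There are labels $\xi_1,\xi_2,\dots$ with $\sum H(\xi_i)<\varepsilon$ such that the edges they record, together with $\mathcal E$, generate the orbit relation on $E$.*

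*Proof.* Exhaust the group acting through $S$ by increasing finite sets $K_i$. Let $\mathcal G_i$ consist of the edges $(x,T_gx)$ with both ends in $E$, with $g\in\Gamma_i$, and with $\alpha(g,x)\in K_i$. Every pair of points of $E$ on the same orbit belongs to some $\mathcal G_i$.

Fix $i$, and let $\mathcal F_n$ be finite relations increasing to the orbit relation, as in (F). Keep every edge of $\mathcal G_i$ that joins different $\mathcal F_n$-classes. Within each $\mathcal F_n$-class, keep a spanning forest of the graph that $\mathcal G_i$ induces on the $(\mathcal E\cap\mathcal F_n)$-classes. The kept edges and $\mathcal E$ together generate a relation containing $\mathcal G_i$.

The set of points at which a kept edge starts has measure at most
$$\mu\{x:T_gx\notin[x]_{\mathcal F_n}\text{ for some }g\in\Gamma_i\}+\int_E\frac{d\mu(x)}{\#[x]_{\mathcal E\cap\mathcal F_n}}.$$
Both terms tend to $0$ as $n\to\infty$.

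Let $\xi_i$ record the kept edges and be blank elsewhere. Its values lie in a finite set that does not depend on $n$. So $H(\xi_i)<2^{-i}\varepsilon$ for large $n$. □

*Proof of Theorem* 2.5. By Lemma 2.2 there is a code $w$ such that
$$W(x)=\max_{s\in\Sigma}w(\alpha(s,x))$$
satisfies $\int W^{1/d}\,d\mu<\infty$.

Fix $\varepsilon>0$, and let $\Omega$ be a Bernoulli action of $\Gamma$ with entropy $\varepsilon$. Let $\tilde T$ be the product action on $X\times\Omega$. Lift $S$ to an action $\tilde S$ with the same orbits as $\tilde T$, using the same cocycles. These cocycles depend only on $x$, so (A) and (B) give
$$h(\tilde T)=h(T)+\varepsilon,\qquad h(\tilde S)=h(S)+\varepsilon. \tag{4.1}$$

Put $N_0=\Omega$, and let $N_{j+1}$ be a maximal measurable subset of $N_j$ whose points are at mutual distance greater than $2^{j+1}$. The growth hypothesis gives $\mu(N_j)\le C2^{-jd}$.

Each point of $N_j\setminus N_{j+1}$ is within distance $2^{j+1}$ of $N_{j+1}$. Choose measurably a path from it to $N_{j+1}$ with at most $2^{j+1}$ steps. Lift these paths to $X\times\Omega$ and call them *links of level $j$*. Starting from any point and following links, we obtain an infinite chain whose levels strictly increase.

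Call a link of level $j$ *light* if $W\le2^{jd}$ at the start of each of its steps. The links depend only on $\omega\in\Omega$, while $W$ depends only on $x$. So, conditionally on $\omega\in N_m$, the probability that the chain from $(x,\omega)$ contains a link that is not light is at most
$$\sum_{j\ge m}2^{j+1}\mu\{W^{1/d}>2^j\}. \tag{4.2}$$
This tends to $0$ as $m\to\infty$, because $W^{1/d}$ is integrable.

Define a label $\xi$, blank off $X\times N_m$, as follows. At the start of a light link, it lists the values of $\alpha$ along the steps. At the start of any other link, it takes one special value.

Given $\omega$, code the special value with length $\log 2$. Code a list with length $\log 2$ plus the sum of the $w$-lengths of its entries. Entropy is at most expected code length, so
$$H(\xi\,|\,\Omega)\le\sum_{j\ge m}C2^{-jd}\Big(\log2+2^{j+1}\int_{\{W\le2^{jd}\}}W\,d\mu\Big). \tag{4.3}$$
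Since $d>1$,
$$W\sum_{j\ge0\,:\,2^{j}\ge W^{1/d}}2^{j(1-d)}\le C'W^{1/d}.$$
The series in (4.3) therefore converges, and its tail tends to $0$.

Fix $m$ so that (4.2) is less than $1$ and (4.3) is less than $\varepsilon$. Let $E$ be the set of points of $X\times N_m$ whose chains consist of light links. It has positive measure, and a link starting in $E$ ends in $E$. The links thus generate a relation $\mathcal E$ on $E$ with infinite classes.

Apply Lemma 4.2 to $\mathcal E$. Let $\mathcal A$ be the $\tilde T$-invariant $\sigma$-algebra generated by $\Omega$, $\xi$ and the labels $\xi_i$. Then $E\in\mathcal A$, the action on $\mathcal A$ is free, and
$$h(\tilde T,\mathcal A)\le\varepsilon+H(\xi\,|\,\Omega)+\sum_iH(\xi_i)<3\varepsilon.$$

Any two points of $E$ on one orbit are joined by a finite path of light links and recorded edges, traversed in either direction. The value of $\alpha$ between them is the product of the recorded values, or their inverses, along that path. Hence the hypothesis of Lemma 4.1 holds, and
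$$h(\tilde T)\le h(\tilde S)+3\varepsilon.$$
By (4.1), $h(T)\le h(S)+3\varepsilon$. Since $\varepsilon$ was arbitrary, the theorem follows. □

## 5. Final comments

Part (II) of Theorem 2.3 shows that the exponent $1/d$ cannot be lowered. One might hope instead to keep the exponent $1$ in every dimension. The following example rules this out.

PROPOSITION 5.1. *For $d\ge2$ there are two free ergodic actions of $\mathbb Z^d$ of entropy zero that are not Shannon orbit equivalent.*

*Proof.* Let $T$ be the translation action on the $d$-th power of the dyadic integers. Let $S$ be its product with the action on $[0,1]^{\mathbb Z}$ in which $e_1$ shifts and the other generators act trivially. Both actions are free and ergodic, and both have entropy zero. The single transformation $S_{e_1}$ has infinite entropy.

Suppose a copy of $S$ has the same orbits as $T$. Let $P_m$ be the partition into residue classes modulo $2^m$. The values of $P_m$ along an $S_{e_1}$-orbit are determined by the initial value and by the values of $\beta(e_1,\cdot)$ along that orbit. Hence $h(S_{e_1},P_m)\le H(\beta(e_1,\cdot))$ for every $m$. The $P_m$ increase to the whole $\sigma$-algebra, so $H(\beta(e_1,\cdot))=\infty$. □

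We do not know whether entropy fails to be a complete invariant for every $p$ with $1/d<p<1$.

Theorem 2.3 compares two actions of one group. For groups of polynomial growth of degrees $d,d'\ge2$, Theorem 2.5 shows that entropy is preserved when $\alpha$ is $(1/d)$-Shannon and $\beta$ is $(1/d')$-Shannon. Does equality of entropy always yield such an orbit equivalence? Our construction begins with an approximate conjugacy and does not answer this.

Finally, the classification is proved only for polynomial growth. For amenable groups of faster growth, Theorem 2.5 shows that every positive exponent preserves entropy. The cost of moving a cell is governed by the ratio of its boundary to its volume. This suggests that a slowly growing function of the information, related to the isoperimetric profile, should take the place of the power $1/d$. It would be interesting to know whether any condition of that kind isolates entropy exactly.

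## References

[1] T. Austin, Behaviour of entropy under bounded and integrable orbit equivalence, *Geom. Funct. Anal.* **26** (2016).

[2] T. Austin, Measure concentration and the weak Pinsker property, *Publ. Math. IHÉS* **128** (2018).

[3] R. M. Belinskaya, Partitions of Lebesgue space in trajectories defined by ergodic automorphisms, *Funct. Anal. Appl.* **2** (1968).

[4] G. Calinescu, H. Karloff and Y. Rabani, Approximation algorithms for the 0-extension problem, *SIAM J. Comput.* **34** (2005).

[5] A. Carderi, M. Joseph, F. Le Maître and R. Tessera, Belinskaya's theorem is optimal, *Fund. Math.* **263** (2023).

[6] A. Connes, J. Feldman and B. Weiss, An amenable equivalence relation is generated by a single transformation, *Ergodic Theory Dynam. Systems* **1** (1981).

[7] C. Correia, Rank-one systems, flexible classes and Shannon orbit equivalence, *Ergodic Theory Dynam. Systems* **45** (2025).

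[8] C. Correia, Odomutants and flexibility results for quantitative orbit equivalence, preprint, 2025.

[9] H. A. Dye, On groups of measure preserving transformations I, *Amer. J. Math.* **81** (1959).

[10] M. Gromov, Groups of polynomial growth and expanding maps, *Publ. Math. IHÉS* **53** (1981).

[11] J. W. Kammeyer and D. J. Rudolph, *Restricted Orbit Equivalence for Actions of Discrete Amenable Groups*, Cambridge Univ. Press, 2002.

[12] D. Kerr and H. Li, Entropy, Shannon orbit equivalence, and sparse connectivity, *Math. Ann.* **380** (2021).

[13] D. Kerr and H. Li, Entropy, virtual Abelianness and Shannon orbit equivalence, *Ergodic Theory Dynam. Systems* **44** (2024).

[14] D. S. Ornstein and B. Weiss, Ergodic theory of amenable group actions I: The Rohlin lemma, *Bull. Amer. Math. Soc.* **2** (1980).

[15] D. S. Ornstein and B. Weiss, Entropy and isomorphism theorems for actions of amenable groups, *J. Analyse Math.* **48** (1987).

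[16] D. J. Rudolph, Restricted orbit equivalence, *Mem. Amer. Math. Soc.* **54** (1985), no. 323.

[17] D. J. Rudolph and B. Weiss, Entropy and mixing for amenable group actions, *Ann. of Math.* **151** (2000).

[18] B. Seward, Krieger's finite generator theorem for actions of countable groups I, *Invent. Math.* **215** (2019).

[19] T. Ward and Q. Zhang, The Abramov–Rokhlin entropy addition formula for amenable group actions, *Monatsh. Math.* **114** (1992).

[20] B. Weiss, Monotileable amenable groups, in *Topology, Ergodic Theory, Real Algebraic Geometry*, Amer. Math. Soc. Transl. Ser. 2, **202** (2001).
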